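\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\epsilon}
\newcommand{\ga}{\gamma}
\newcommand{\ze}{\zeta}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\slk}{sl}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\wri}{wr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Var}{Var}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{defi}[prop]{Definition}
\newtheorem{conj}[prop]{Conjecture}

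\begin{document}

\title[Large $N$ duality and Plateau's problem]{Planar large $N$ duality and Plateau's problem in three-space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the planar limit of the Chern-Simons invariant of a knot is a count of minimal discs spanning the knot in ordinary three-space. For a generic smooth Jordan curve in $\RR^3$, the HOMFLYPT polynomial at $z=0$ is a sum over the disc-type solutions of Plateau's problem, with explicit weights determined by the Morse index, the self-linking number and the number of branch points. In particular, a generic curve of knot type $K$ bounds at least $|P_K(\sqrt{-1},0)|$ immersed minimal discs.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

Large $N$ duality, proposed by 't Hooft \cite{tH} and developed for Chern-Simons theory by Witten \cite{Wit}, Gopakumar-Vafa \cite{GV} and Ooguri-Vafa \cite{OV}, converts quantum knot invariants into counts of surfaces. It makes three predictions about the HOMFLYPT polynomial $P_K(a,z)$ of a knot $K$.
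\begin{enumerate}
\item[O1.] $P_K(a,z)$ is a sum over bordered surfaces whose boundary condition is determined by $K$.
\item[O2.] Only discs contribute to the planar limit $P_K(a,0)$.
\item[O3.] The surfaces can be taken to be holomorphic curves in a Calabi-Yau threefold, with boundary on a Lagrangian submanifold.
\end{enumerate}

This duality led to the topological vertex \cite{AKMV}, whose mathematical theory was built by Li, Liu, Liu and Zhou \cite{LLLZ}. For arbitrary links it was established by Ekholm and Shende \cite{ES}. In both works the surfaces lie in an auxiliary six-manifold, and they are counted virtually or after perturbation.

A knot in $\RR^3$ already comes with a distinguished collection of surfaces, namely the solutions of Plateau's problem. We show that O2 holds for these surfaces. To a minimal disc $X$ in $\RR^3$ without boundary branch points we attach three integers: its Morse index $\ind(X)$ for the Douglas functional, its number $b(X)$ of branch points, and the linking number $\slk(X)$ of its boundary with the push-off of the boundary along the unit normal of $X$.

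\begin{theo}[soap film formula]\label{thm:main}
There is an open and dense set of smooth Jordan curves in $\RR^3$, called regular, with the following property. A regular curve of knot type $K$ bounds finitely many minimal discs $X$, their branch points are simple and interior, and
\begin{equation}\label{eqn:main}
P_K(a,0)=\sum_X(-1)^{\ind(X)+b(X)}\,a^{\slk(X)}\,(a+a^{-1})^{b(X)}.
\end{equation}
\end{theo}

Branch points cannot be removed by perturbing the curve within $\RR^3$, so they are an essential part of \eqref{eqn:main}. Their weight vanishes at $a=\sqrt{-1}$.

\begin{coro}\label{cor:immersed}
A regular curve of knot type $K$ bounds at least $|P_K(\sqrt{-1},0)|$ immersed minimal discs.
\end{coro}

The bound is $3$ for the trefoil and $3^k$ for a connected sum of $k$ trefoils. For the $(p,p+1)$ torus knots it is the sequence $3,11,45,197,\dots$ of little Schr\"oder numbers.

The proof has five steps.
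\begin{enumerate}
\item[R1.] We define regular curves and deduce from the theory of B\"ohme and Tromba that they are generic ({\bf Proposition \ref{prop:generic}}).
\item[R2.] We bend the curve into a sphere in $\RR^4$, where a graded count of minimal discs defines a knot invariant $N_K(a)$ ({\bf Proposition \ref{prop:N}}).
\item[R3.] Under a small deformation into $\RR^4$, a disc with $b$ branch points splits into $2^b$ immersed discs. We compute their signs and gradings, and find that $N_K(a)$ is the right hand side of \eqref{eqn:main} ({\bf Theorem \ref{thm:three}}).
\item[R4.] We degenerate the curve to a multiply covered circle, and express $N_K(a)$ as an Euler number on a Hurwitz space of branched covers of the disc ({\bf Theorem \ref{thm:braid}}).
\item[R5.] We prove a gluing formula for these Euler numbers ({\bf Theorem \ref{thm:glue}}). It is the skein relation of $P_K(a,0)$.
\end{enumerate}
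The main analytic point is a compactness statement, {\bf Lemma \ref{lem:ghost}}, which serves for both R4 and R5. It lets us carry out the gluing with explicit rational functions.

At $a=1$, formula \eqref{eqn:main} is independent of the knot and becomes Tromba's Morse equality \cite{Tro1,Tro2}, in which a branched disc has local degree $\pm2^b$. Generic finiteness is due to B\"ohme and Tromba \cite{BT}, and the degree theory in R2 follows Tromba and White \cite{Whi}.

The closest earlier work is that of Fine \cite{Fin}. He defined a knot invariant by counting minimal discs in hyperbolic four-space, graded by self-linking number, and proposed that it is related to the HOMFLYPT polynomial. Numerical evidence is given in \cite{SU}. We owe the grading in R2 to him, and the identity $N_K(a)=P_K(a,0)$, which we need as an intermediate step, is a Euclidean counterpart of his conjecture for discs. The view of the skein relation as wall-crossing comes from \cite{ES}. Braiding a knot around a circle in order to count discs was used for knot contact homology in \cite{EENS}.

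Our result covers only the planar limit. A formula in all genera is proposed in {\bf Conjecture \ref{conj:all}}, which we do not prove.

Section \ref{sec:pre} collects background. Steps R1 to R5 occupy Sections \ref{sec:branch} to \ref{sec:glue}, one section each. Section \ref{sec:ex} treats non-generic curves, torus knots and the conjecture.

\section{Definitions and Previous Results}\label{sec:pre}

\subsection{The Planar HOMFLYPT Polynomial}
We normalize $P$ by $a^{-1}P_{L_+}-aP_{L_-}=zP_{L_0}$ and $P_{\rm unknot}=1$. For a knot write $P_K(a)=P_K(a,0)$. Suppose that the knots $K_+,K_-$ differ at one crossing, and that the oriented smoothing has components $K_1,K_2$. By \cite[Proposition 22]{LM},
\begin{equation}\label{eqn:skein}
a^{-1}P_{K_+}(a)-aP_{K_-}(a)=(a^{-1}-a)\,a^{2\lk(K_1,K_2)}P_{K_1}(a)P_{K_2}(a).
\end{equation}

\begin{lemm}\label{lem:unique}
A knot invariant which equals $1$ on the unknot and satisfies \eqref{eqn:skein} at every crossing of every closed braid is equal to $P_K(a)$.
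\end{lemm}
\begin{proof}
Every knot is a closed braid, and the diagram can be unknotted by crossing changes. The knots $K_1,K_2$ have fewer strands, so we may use induction on the number of strands.
\end{proof}

\subsection{Minimal Discs}
Let $D$ be the open unit disc, with coordinate $\ze=re^{i\theta}$, and let $\pa=\pa/\pa\ze$. For a function $g$ on the circle, $Hg$ is its harmonic extension and $\Lambda g=\pa_rHg|_{r=1}$. The dot product is extended complex bilinearly.

Fix $k\geq10$. A \emph{Jordan curve} is a $C^k$ embedding $\ga:\RR/2\pi\ZZ\to\RR^d$. Let $u$ be a continuous monotone map of degree one from the circle to $\RR/2\pi\ZZ$, and put
$$
X=H(\ga\circ u),\qquad Q_\ga(u)=\pa X\cdot\pa X,\qquad E_\ga(u)=\frac12\int_D|\nabla X|^2 .
$$
We call $X$, or $u$, a \emph{minimal disc} of $\ga$ if $Q_\ga(u)=0$. Discs which differ by an automorphism of $D$ are identified. By boundary regularity \cite[Chapter 2]{DHT}, $u$ is then a $C^{k-1}$ homeomorphism, and $\pa X$ has finitely many zeros in $\bar D$. These are the \emph{branch points}. Each minimal disc has a unique \emph{normalized} representative, for which $u(2\pi l/3)=2\pi l/3$ for $l=0,1,2$.

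Minimal discs are critical points of the Douglas functional $E_\ga$. Its first variation is
\begin{equation}\label{eqn:first}
dE_\ga(u)v=\int Gv\,d\theta,\qquad G=\Lambda(\ga\circ u)\cdot\ga'(u),\qquad u'G=-2\im\bigl(\ze^2Q_\ga(u)\bigr).
\end{equation}
The linearization $L$ of $G$ is self-adjoint, and equals $|\ga'(u)|^2\Lambda$ plus an operator of order zero. We let $\ind(X)$ be the number of its negative eigenvalues. The kernel of $L$ contains the \emph{M\"obius fields}, which are spanned by $u'$, $u'\cos\theta$ and $u'\sin\theta$. We call $X$ \emph{nondegenerate} if the kernel contains nothing else. For a variation $v$ of $u$ we write $Y_v=H(\ga'(u)v)$.

Let $\cU$ be the space of normalized $u\in W^{2,2}$ with $u'>0$. Let $\cA$ be the Banach algebra of holomorphic functions on $D$ with boundary values in $W^{1,2}$. The map $(\ga,u)\mapsto Q_\ga(u)\in\cA$ is $C^4$. At a minimal disc $u\in\cU$, its derivative in $u$ satisfies
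\begin{equation}\label{eqn:DQ}
DQ(v)=2\,\pa X\cdot\pa Y_v,\qquad u'Lv=-2\im\bigl(\ze^2DQ(v)\bigr).
\end{equation}
The map $Q\mapsto\im(\ze^2Q)$ identifies $\cA$ with the real $W^{1,2}$ functions orthogonal to $1,\cos\theta,\sin\theta$, and $T_u\cU$ is complementary to the M\"obius fields. So $DQ:T_u\cU\to\cA$ represents the Hessian of $E_\ga$ modulo M\"obius fields. In particular it is Fredholm of index zero.

\subsection{Compactness}
The following estimate is classical. We include a proof because we need it when the limiting curve is only immersed.

\begin{lemm}\label{lem:compact}
Let Jordan curves $\ga_j$ converge in $C^k$ to an immersion $\ga$, and let $u_j$ be a minimal disc of $\ga_j$. If the $u_j$ are equicontinuous, a subsequence converges in $C^2$. This is the case if $\ga$ is a Jordan curve and the $u_j$ are normalized.
\end{lemm}
\begin{proof}
The last sentence follows from the isoperimetric inequality and the Courant-Lebesgue lemma.

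For the first, we may parametrize the curves with constant speed. We drop the index $j$ and lift $u$ to $\RR$. The equation $G=0$ reads
$$
\Lambda(u-\theta)=\int_{-\pi}^{\pi}\frac{R(u(\theta),u(\theta+s))}{4\pi\sin^2(s/2)}\,ds,
$$
where $R(t,t')=|\ga'|^{-2}\ga'(t)\cdot(\ga(t')-\ga(t))-(t'-t)$ is divisible by $(t'-t)^3$. Let $M=\max u'$, and let $\varpi$ be a common modulus of continuity. Differentiating in $\theta$ gives, for every $\delta>0$,
$$
\|\Lambda u'\|_\infty\leq CM\int\frac{\min(M|s|,\varpi(|s|))^2}{s^2}\,ds\leq C\varpi(\delta)M^2+CM/\delta .
$$
By interpolation, $\|u'-1\|_\infty^2\leq C\|\Lambda u'\|_\infty$. Taking $\delta$ small, we see that $M$ and $\|\Lambda u'\|_\infty$ are bounded. Hence $u$ is bounded in $C^{1,1/2}$. The differentiated equation now bounds $\Lambda u'$ in $C^{1/2}$, so $u$ is bounded in $C^{2,1/2}$.
\end{proof}

\subsection{Branching Strata}
We use the following consequence of the index theorem of B\"ohme and Tromba.

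\begin{theo}[\cite{BT}]\label{thm:BT}
The smooth Jordan curves in $\RR^3$ none of whose minimal discs has a boundary branch point are dense in the $C^\infty$ topology.
\end{theo}

We also recall their description of interior branching, in the form needed below. Let $\lambda=(\lambda_1,\dots,\lambda_p)$ be positive integers with sum $|\lambda|$; we allow $p=0$. Let $\cM_\lambda$ be the set of $(\ga,u,c)$ such that $u\in\cU$ is a minimal disc of $\ga$ whose branch points are exactly $c_1,\dots,c_p\in D$, with orders $\lambda_1,\dots,\lambda_p$.

\begin{lemm}\label{lem:strata}
$\cM_\lambda$ is a Banach manifold, and the projection $\pi_\lambda(\ga,u,c)=\ga$ is Fredholm of index $2p-(2d-4)|\lambda|$. If all $\lambda_l=1$, then
$$
\ker d\pi_\lambda\cong\{v\in\ker DQ:\ \pa Y_v(c_l)\in\CC\,\pa^2X(c_l)\text{ for all }l\}.
$$
\end{lemm}
\begin{proof}
Put $\Pi=\prod(\ze-c_l)^{\lambda_l}$. Locally $\cM_\lambda$ is cut out by two equations: the remainder of $\pa X$ on division by $\Pi$ vanishes, and the quotient of $Q$ by $\Pi^2$ vanishes. Taking this quotient is a surjection $\cA\to\cA$ whose kernel has real dimension $4|\lambda|$. So the derivative of the system in $(u,c)$ is Fredholm of index $2p+4|\lambda|-2d|\lambda|$, and its kernel is as stated.

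It remains to see that the full derivative has dense image. Variations of $\ga$ move $\pa X$ through a dense subspace of $\cA^d$, so the first equation is submersive. On its zero set we have $\pa X=\Pi\psi$, and the second equation is $\psi\cdot\psi=0$. Since $\psi$ has no zero in $\bar D$, its components generate the unit ideal of $\cA$. Hence the variations $2\psi\cdot\delta\psi$ are dense in $\cA$.
\end{proof}

\section{Branch Points and Regular Curves}\label{sec:branch}

\subsection{Normal Euler Numbers}\label{sec:euler}
Identify $\RR^4$ with $\CC^2$, and orient $S^3$ as the boundary of the ball. Let $X:\bar D\to\RR^4$ be a conformal immersion, and let $\nu:\bar D\to\RR^4$ be continuous and nowhere tangent to $X$ along the circle. We let $e(X,\nu)$ be the algebraic number of zeros of the normal component of $\nu$.

Suppose that the boundary curve $\ga$ projects radially to an embedded knot in $S^3$, and that
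\begin{equation}\label{eqn:radial}
X\cdot\pa_rX>0\quad\text{on the circle}.
\end{equation}
Then along the circle the normal plane of $X$ maps isomorphically onto $\RR^4/\langle\ga,\ga'\rangle$, which is the normal bundle of the knot. Thus $\nu$ frames the knot; let $\lk(\nu)$ be the framing number. We fix the sign convention for $e$, once and for all, so that
\begin{equation}\label{eqn:sl}
\slk(X)=\lk(\nu)-e(X,\nu)
\end{equation}
is independent of $\nu$. If $X$ is embedded in a ball with boundary on its sphere, then $\slk(X)=0$.

\subsection{Unfolding a Simple Branch Point}
The next lemma computes the change of $e$ at a branch point; compare \cite{Vil}.

\begin{lemm}\label{lem:unfold}
Let $X_j\to X$ be a uniformly convergent sequence of conformal harmonic maps from a neighborhood of $c\in\CC$ to $\RR^4$. Suppose that the $X_j$ are immersions and that $c$ is a simple branch point of $X$. Put $A=\pa^2X(c)$, and let $T$ be the plane spanned by $\re A$ and $\im A$. Let $c_j\to c$ be the zero of $\bar A\cdot\pa X_j$, and assume that $\pa X_j(c_j)/|\pa X_j(c_j)|$ converges to $\omega$.
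\begin{enumerate}
\item The vector $\omega$ lies on one of the two null lines of $T^\perp\otimes\CC$.
\item If $\nu(c)\notin T$, then a small disc about $c$ contributes $\pm1$ to $e(X_j,\nu)$ for large $j$. The sign depends only on the oriented plane $T$ and on the null line, and is opposite for the two lines. It is $+1$ for $X_j=(\ze^2,\ep_j\ze)$.
\end{enumerate}
\end{lemm}
\begin{proof}
Put $\rho_j=|\pa X_j(c_j)|$. Then $\rho_j^{-1}\pa X_j(c_j+\rho_j\eta)\to\omega+A\eta$. The limit is null for all $\eta$, so $\omega\cdot\omega=\omega\cdot A=0$. Also $\omega\cdot\bar A=0$. This proves (1).

We have $\pa X_j(\ze)=\pa X_j(c_j)+(\ze-c_j)(A+o(1))$ as $j\to\infty$ and $\ze\to c$. So for large $R$ and $j$, the tangent planes of $X_j$ are close to $T$ on the annulus $R\rho_j\leq|\ze-c_j|\leq1/R$. The contribution can therefore be computed on the rescaled limit with the constant field $\nu(c)$, which we may deform into $T^\perp$.

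In suitable complex coordinates on $T$ and $T^\perp$, the limit is $\eta\mapsto(\eta^2,\eta)$. Its normal bundle is trivialized by $(x,y)\mapsto x-2\eta y$, so a nonzero vector of $T^\perp$ gives a section with one simple zero. A reflection of $T^\perp$ exchanges the null lines and reverses the sign.

Finally, the disc $(\ze^2,\ep\ze)$ is embedded, while $\nu=(0,1)$ has $\lk(\nu)=1$. So $e=1$ by \eqref{eqn:sl}.
\end{proof}

\subsection{Regular Curves}
For a minimal disc in $\RR^3$ without boundary branch points, the unit normal $\nu$ extends continuously to $\bar D$.

\begin{defi}[regular curves]
A minimal disc in $\RR^3$ is \emph{regular} if its branch points $c_1,\dots,c_b$ are simple and interior, and the map
\begin{equation}\label{eqn:xi}
\xi:\ker DQ\to\CC^b,\qquad \xi_l(v)=\nu(c_l)\cdot\pa Y_v(c_l),
\end{equation}
is injective. A Jordan curve is \emph{regular} if all its minimal discs are regular.
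\end{defi}

If $v\in\ker DQ$, then $\pa^2X(c_l)\cdot\pa Y_v(c_l)=0$ by \eqref{eqn:DQ}. The orthogonal complement in $\CC^3$ of the null vector $\pa^2X(c_l)$ is spanned by this vector and $\nu(c_l)$. Hence
\begin{equation}\label{eqn:Yc}
\pa Y_v(c_l)\in\xi_l(v)\,\nu(c_l)+\CC\,\pa^2X(c_l),\qquad \pa Y_v(c_l)\cdot\pa Y_v(c_l)=\xi_l(v)^2 .
\end{equation}

\begin{prop}\label{prop:generic}
Regular curves are open and dense among smooth Jordan curves in $\RR^3$, and each bounds finitely many minimal discs.
\end{prop}
\begin{proof}
For $d=3$ the index of $\pi_\lambda$ is zero if all $\lambda_l=1$, and negative otherwise. By Lemma \ref{lem:strata} and \eqref{eqn:Yc}, the regular discs are exactly the regular points of the maps $\pi_\lambda$.

Let $\ga$ be regular, let $\ga_j\to\ga$, and let $X_j$ be a minimal disc of $\ga_j$. By Lemma \ref{lem:compact} we may assume that $X_j\to X$. Near each branch point of $X$, the disc $X_j$ has at most one branch point, counted with order. It has exactly one for large $j$, since otherwise Lemma \ref{lem:unfold}(1) would make the unit normal a null vector. So $X_j$ eventually lies in the same $\cM_\lambda$ as $X$. As $\pi_\lambda$ is a local diffeomorphism at $X$, openness and finiteness follow.

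By Lemma \ref{lem:compact}, the condition in Theorem \ref{thm:BT} is open in $C^k$. Density now follows from that theorem and the Sard-Smale theorem, applied for each $k$.
\end{proof}

\section{Invariance of the Disc Count}\label{sec:inv}

In this section $d=4$. Let $\cO$ be a connected open set of Jordan curves. Let $\cV$ be an open subset of the space of pairs $(\ga,u)$ in which $\ga\in\cO$ and $u\in\cU$ is a minimal disc of $\ga$. Assume that $\cV\to\cO$ is proper. We call $\ga$ \emph{good} if all discs in the fiber $\cV_\ga$ are immersed and nondegenerate.

\begin{lemm}\label{lem:degree}
Good curves are dense in $\cO$. If $m$ is a locally constant integer function on the set of immersed discs in $\cV$, then
$$
\sum_{X\in\cV_\ga}(-1)^{\ind(X)}a^{m(X)}
$$
is the same for all good $\ga$.
\end{lemm}
\begin{proof}
By Lemma \ref{lem:strata}, the projection has index $0$ on the stratum of immersed discs and index at most $-2$ on every other stratum. So by Sard-Smale the good curves are dense, and any two are joined by a path which is transverse to the first projection and misses the images of the others. Over this path $\cV$ is a compact one-manifold, on whose components $m$ is constant.

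The operators $DQ$ represent self-adjoint elliptic operators which are bounded below. Such operators form a convex set, so their determinant line has a trivialization in which an invertible operator has the sign $(-1)^{\ind}$. This orients the one-manifold with the required boundary signs, as in \cite{Tro1} and \cite[Section 5]{Whi}.
\end{proof}

Call a Jordan curve in $\RR^4\setminus\{0\}$ \emph{admissible} if its radial projection is an embedding and all its minimal discs satisfy \eqref{eqn:radial}. Admissibility is an open condition by Lemma \ref{lem:compact}. Every Jordan curve in $S^3$ is admissible, by the Hopf lemma for the subharmonic function $|X|^2$. So the curves in $S^3$ of a given oriented knot type lie in one component $\cO$ of the set of admissible curves. Applying Lemma \ref{lem:degree} to all discs over $\cO$, with $m=\slk$, we obtain the following.

\begin{prop}\label{prop:N}
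There is a knot invariant $N_K(a)\in\ZZ[a^{\pm1}]$ such that
$$
N_K(a)=\sum_X(-1)^{\ind(X)}a^{\slk(X)},
$$
where $X$ runs over the minimal discs of any good curve sufficiently close to a curve of type $K$ in $S^3$.
\end{prop}

By scaling and translation, $S^3$ can be replaced by any round sphere.

\section{Contribution from Each Disc in Three-Space}\label{sec:local}

\begin{theo}\label{thm:three}
For a regular curve of type $K$ in $\RR^3$, the right hand side of \eqref{eqn:main} equals $N_K(a)$.
\end{theo}

Let $X$ be a minimal disc of a regular curve $\ga$, with normalized parametrization $u$, unit normal $\nu$ and branch points $c_1,\dots,c_b$. We regard $\ga$ as a curve in $\RR^3\times0\subset\RR^4$; its minimal discs stay in $\RR^3$.

Choose a small ball about $u$ in $\cU$ whose closure contains no other minimal disc of $\ga$. Then choose a small ball $\cO$ about $\ga$ in the space of curves in $\RR^4$. By Lemma \ref{lem:compact}, the minimal discs in the first ball form a space $\cV$ which is proper over $\cO$. Lemma \ref{lem:degree}, with $m=-e(\,\cdot\,,\nu)$, defines a Laurent polynomial $N_X(a)$.

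\begin{prop}\label{prop:local}
$N_X(a)=(-1)^{\ind(X)+b}(a+a^{-1})^b$.
\end{prop}
\begin{proof}
Choose a smooth real function $h$ such that $h_l=\pa H(h\circ u)(c_l)\neq0$ for all $l$. We compute with the curve $(\ga,\ep h)$ for small $\ep>0$. Its minimal discs near $u$ are the solutions of
\begin{equation}\label{eqn:pert}
Q_\ga(u+v)+\ep^2\bigl(\pa H(h\circ(u+v))\bigr)^2=0 .
\end{equation}

\smallskip
{\sl 1. The solutions.} Let $J=\ker DQ$. By \eqref{eqn:DQ}, the image of $DQ$ lies in the subspace $\cA_0$ of functions vanishing at all $c_l$, which has real codimension $2b$. Since $DQ$ has index zero and \eqref{eqn:xi} is injective, the image is $\cA_0$ and $\xi:J\to\CC^b$ is an isomorphism. Write $v_\xi$ for its inverse.

By the implicit function theorem, the projection of \eqref{eqn:pert} to $\cA_0$ is solved by $v=v_\xi+O(|\xi|^2+\ep^2)$. The remaining equations say that \eqref{eqn:pert} holds at each $c_l$. Since $\pa X(c_l)=0$, formula \eqref{eqn:Yc} turns them into
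$$
\xi_l^2+\ep^2h_l^2+O(|\xi|^3+\ep^3)=0,\qquad l=1,\dots,b .
$$
Every small solution has $\xi=O(\ep)$. Rescaling by $\ep$, we find exactly $2^b$ solutions, all nondegenerate:
$$
u_\ep=u+\ep v_0+O(\ep^2),\qquad v_0\in J,\quad \xi_l(v_0)=\pm ih_l .
$$

\smallskip
{\sl 2. The gradings.} Let $X_\ep$ be the disc given by $u_\ep$. By \eqref{eqn:Yc},
$$
\ep^{-1}\pa X_\ep(c_l+\ep\eta)\longrightarrow h_l\bigl(\pm i\nu(c_l),1\bigr)+(\eta+\mathrm{const})\bigl(\pa^2X(c_l),0\bigr).
$$
The limit has no zero, and $\pa X_\ep$ has no zero at distance much larger than $\ep$ from the points $c_l$. So $X_\ep$ is immersed. The two signs give the two null lines of Lemma \ref{lem:unfold}. Away from the $c_l$, the field $\nu$ is not tangent to $X_\ep$. Therefore the sum of $a^{-e(X_\ep,\nu)}$ over the $2^b$ solutions is $(a+a^{-1})^b$.

\smallskip
{\sl 3. The indices.} For $v\in J$ we have $Q_\ga(u+tv)=t^2Q_2+O(t^3)$ with $Q_2(c_l)=\xi_l(v)^2$. For $\tilde v\in J$, formula \eqref{eqn:first} gives
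$$
d^3E_\ga(u)(v,v,\tilde v)=\ell_{\tilde v}(Q_2),\qquad \ell_{\tilde v}(Q)=-4\int\im(\ze^2Q)\,\frac{\tilde v}{u'}\,d\theta .
$$
Since $L$ is self-adjoint, $\ell_{\tilde v}$ vanishes on $\cA_0$. So $\ell_{\tilde v}(Q)=\re\sum\alpha_l(\tilde v)Q(c_l)$ for a real linear map $\alpha:J\to\CC^b$. If $\ell_{\tilde v}=0$ then $\tilde v$ is a M\"obius field, so $\alpha$ is an isomorphism. Polarizing, we get
$$
d^3E_\ga(u)(v_1,v_2,v_3)=\re\sum_l\xi_l(v_1)\,\xi_l(v_2)\,\alpha_l(v_3)\qquad(v_1,v_2,v_3\in J).
$$
The left side is symmetric. Taking $v_1=v_0$ shows that the form $d^3E_\ga(u)(v_0,\cdot,\cdot)$ is nondegenerate on $J$. Taking $v_3=v_0$ shows that it is the real part of a complex bilinear form. So its signature is $(b,b)$.

This form is the derivative at $\ep=0$ of the Hessian at $u_\ep$, restricted to $J$. Hence among the $2b+3$ zero eigenvalues of $L$, there are $b$ which become positive and $b$ which become negative. The other three remain zero because of the M\"obius fields. Thus $\ind(X_\ep)=\ind(X)+b$.
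\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:three}]
Lift $\ga$ vertically to a sphere of radius $R$ tangent to $\RR^3\times0$ at the origin, on the side for which the orientations agree. The lifted curve has type $K$ and converges to $\ga$ as $R\to\infty$. Take $R$ large, and take a good curve very close to the lift.

By Lemma \ref{lem:compact}, each of its minimal discs $X'$ is close to a unique minimal disc $X$ of $\ga$. The radial direction of the sphere is nearly vertical, so the unit normal $\nu$ of $X$ has $\lk(\nu)=\slk(X)$. By \eqref{eqn:sl}, $\slk(X')=\slk(X)-e(X',\nu)$. Hence $N_K(a)=\sum_Xa^{\slk(X)}N_X(a)$, and Proposition \ref{prop:local} completes the proof.
\end{proof}

\section{Braids and Hurwitz Spaces}\label{sec:braid}

Fix $n\geq1$. A \emph{braid} is a smooth function $\beta:\RR/2\pi\ZZ\to\CC$ such that $\beta(t)\neq\beta(t')$ whenever $t\neq t'$ and $e^{int}=e^{int'}$. Its closure is the knot
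$$
\ga_\ep(t)=\bigl(\sqrt{1-\ep^2|\beta(t)|^2}\;e^{int},\ \ep\beta(t)\bigr)\in S^3,\qquad0<\ep\ll1 .
$$
The constant field $\nu=(0,1)$ has $\lk(\nu)=\wri(\beta)$, the exponent sum of the braid.

\subsection{A Section over the Hurwitz Space}
Let $\cB_n\subset\cU$ be the set of $u$ for which $f=H(e^{inu})$ is holomorphic, and hence a Blaschke product of degree $n$. It is a manifold of dimension $2n-2$. Let $\cB_n^\circ$ be the open subset where the $n-1$ critical points $c_l\in D$ of $f$ are simple.

A tangent vector $v$ to $\cB_n$ gives a holomorphic variation $\delta f$, and $v/u'=\delta f/(i\ze f')$ on the circle. If $f'$ divides $\delta f$, then $v$ is a M\"obius field. Counting dimensions, we see that
\begin{equation}\label{eqn:versal}
v\mapsto\delta f\bmod f'\quad\text{is an isomorphism from $T_u\cB_n$ to }\CC^{n-1}.
\end{equation}
So the critical values $f(c_l)$ are local complex coordinates on $\cB_n^\circ$, and we use them to orient it. It also follows that the complement of $\cB_n^\circ$ is a finite union of submanifolds of codimension at least two, one for each pattern of multiplicities.

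For any smooth $\beta$, not necessarily a braid, and any $u\in\cB_n$, put
$$
w=H(\beta\circ u),\qquad q=\pa w\,\pa\bar w .
$$
By \eqref{eqn:first} and the residue theorem, $dE_\beta(u)v=4\pi\re\sum\Res(q\,\delta f/f')$. By \eqref{eqn:versal}, $u$ is a critical point of $E_\beta|_{\cB_n}$ if and only if $f'$ divides $q$ in $D$. We then call $u$ \emph{$\beta$-critical}. On $\cB_n^\circ$ we have
\begin{equation}\label{eqn:grad}
dE_\beta=4\pi\re\sum_l\frac{\pa w(c_l)\,\pa\bar w(c_l)}{f''(c_l)}\;d\bigl(f(c_l)\bigr).
\end{equation}

Let $\hat\cB_n\to\cB_n^\circ$ be the covering obtained by assigning a sign $\sigma_l=\pm1$ to each $c_l$. The complex vector bundle $\bigoplus_lT^*_{c_l}D$ over $\hat\cB_n$ has a section $F_\beta$ with components
$$
F_{\beta,l}=\begin{cases}\pa\bar w(c_l)\,d\ze,&\sigma_l=+1,\\ \pa w(c_l)\,d\ze,&\sigma_l=-1.\end{cases}
$$
Its zeros project onto the $\beta$-critical points in $\cB_n^\circ$.

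\begin{defi}
We call $\beta$ \emph{tame} if all $\beta$-critical points lie in $\cB_n^\circ$. We call it \emph{generic} if moreover $F_\beta$ is transverse to zero, and $dw(c_l)\neq0$ for all $l$ at each $\beta$-critical point.
\end{defi}

\begin{lemm}\label{lem:tame}
Among the functions which agree with a given one outside a given interval, the generic ones are residual.
\end{lemm}
\begin{proof}
Fix $u$. The derivatives of $\pa w$ and $\bar\pa w$ at finitely many points of $D$ are integrals of $\beta\circ u$ against rational kernels. These kernels have different poles or different pole orders, so they are linearly independent on every arc. Hence the derivatives can be varied independently.

On each stratum of $\cB_n\setminus\cB_n^\circ$, being $\beta$-critical is therefore a finite union of conditions of codimension $2n-2$, which exceeds the dimension of the stratum. On $\hat\cB_n$, the condition $F_\beta=0$ has codimension $2n-2$, and $dw(c_l)=0$ adds two more. The lemma follows from parametric transversality.
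\end{proof}

\subsection{Exclusion of Necks}
Let $\beta_j\to\beta$ in $C^1$ and $\ep_j\to0$. We consider sequences $u_j$ of two kinds. In the first, $\ep_j>0$ and $u_j$ is a minimal disc of the curve $\ga_{\ep_j}$ defined by a braid $\beta_j$. In the second, $\ep_j=0$ and $u_j$ is $\beta_j$-critical. We allow arbitrary M\"obius reparametrizations of $u_j$. By Helly's theorem, a subsequence converges pointwise to a monotone map $u$, which may have jumps.

\begin{lemm}\label{lem:ghost}
If $u$ jumps from $t$ to $t'$, then $e^{int}=e^{int'}$ and $\beta(t)=\beta(t')$.
\end{lemm}
\begin{proof}
Write $H(\ga_{\ep_j}\circ u_j)=(z_j,\ep_jw_j)$ with $w_j=H(\beta_j\circ u_j)$, and put $q_j=\pa w_j\,\pa\bar w_j$. For both kinds of sequences,
\begin{equation}\label{eqn:conf}
\pa z_j\,\pa\bar z_j+\ep_j^2q_j=0,
\end{equation}
and each of $\pa z_j$, $\pa\bar z_j$ either vanishes identically or divides $q_j$ in $D$.

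Reparametrize by M\"obius maps which move the origin sufficiently slowly along the radius to the jump. The new limit takes the values $t$ and $t'$ on two half circles. Then $\lim z_j$ is conformal and has its image in a segment, so it is constant. Thus $e^{int}=e^{int'}$; call this number $z_\infty$. We assume that $\beta(t)\neq\beta(t')$ and derive a contradiction.

\smallskip
{\sl 1. Choice of a base point.} Choose $\kappa>0$ smaller than $|\beta(t_1)-\beta(t_2)|^2/4$ whenever $e^{int_1}=e^{int_2}=z_\infty$ and $\beta(t_1)\neq\beta(t_2)$. Put
$$
\Var_j=H(|\beta_j\circ u_j|^2)-|w_j|^2,\qquad S_j=\{\Var_j\geq\kappa\}\subset D .
$$
The set $S_j$ is compact and contains $0$ for large $j$.

Let $R_j\to\infty$. We argue as in Hofer's lemma. Start from $p=0$. As long as possible, replace $p$ by a point $p'\in S_j$ within hyperbolic distance $R_j$ of $p$ such that $1-|z_j(p')|\leq\frac12(1-|z_j(p)|)$. The process stops because $S_j$ is compact. By the Harnack and Cauchy-Schwarz inequalities, each step changes $z_j$ by at most $e^{R_j}(1-|z_j(p)|^2)^{1/2}$. So the total change tends to zero if $R_j$ grows slowly enough.

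Move the final point to the origin and pass to a new limit $u$. We still have $z_j(0)\to z_\infty$, so $u$ is a step function with $e^{inu}=z_\infty$. Since $\Var_j(0)\geq\kappa$, the limit $w$ of $w_j$ is the harmonic extension of a step function with $m\geq2$ jumps $\ze_1,\dots,\ze_m$. Along the radius to $\ze_l$, the limit of $\Var_j$ tends to a number greater than $\kappa$. So for each $p$ on this radius close to $\ze_l$,
\begin{equation}\label{eqn:hofer}
1-|z_j(p)|\geq\tfrac12(1-|z_j(0)|)\quad\text{for large }j .
\end{equation}

The forms $\pa w\,d\ze$ and $\pa\bar w\,d\ze$ are rational, with simple poles exactly at the $\ze_l$. Each has $m-2$ zeros on the sphere, and reflection in the circle exchanges the two sets of zeros. Therefore
\begin{equation}\label{eqn:zeros}
q=\pa w\,\pa\bar w\ \text{ has at most $m-2$ zeros in }D .
\end{equation}

\smallskip
{\sl 2. Rescaling.} Rotate so that $z_j(0)>0$, and write $z_j=1-y_j+ix_j$. Then $y_j>0$ and $x_j(0)=0$. Put $\mu_j=\max(y_j(0),\ep_j)$, which tends to zero. Harnack's inequality and \eqref{eqn:conf} give
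$$
|\nabla x_j|+|\nabla y_j|\leq C\mu_j(1-|\ze|)^{-2}.
$$
So along a subsequence $x_j/\mu_j\to x$ and $y_j/\mu_j\to y$, both locally uniformly in $D$ and as distributions on the circle, and $\ep_j/\mu_j\to c\geq0$. The limit satisfies
\begin{equation}\label{eqn:limit}
(\pa x)^2+(\pa y)^2+c^2q=0 .
\end{equation}

On a closed arc which contains no jump of $u$, the function $x_j$ is nondecreasing for large $j$. Monotone functions which converge as distributions are locally uniformly bounded. So on such an arc $x_j=O(\mu_j)$, and $y_j=O(x_j^2+\ep_j^2)=o(\mu_j)$. It follows that $y$ is the Poisson integral of a nonnegative measure supported at the jumps of $u$, and that $x$ is nondecreasing between these jumps.

\smallskip
{\sl 3. The case $c=0$.} Here $\mu_j=1-|z_j(0)|$ for large $j$. Since $y_j\geq1-|z_j|$, inequality \eqref{eqn:hofer} shows that the measure has an atom at each $\ze_l$. So $y=\re h$, where $h$ is a proper holomorphic map of degree at least $m$ from $D$ onto a half-plane. Thus $h'$ has at least $m-1$ zeros in $D$.

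By \eqref{eqn:limit}, $\pa x=\pm i\pa y$, so one of $\pa z_j/\mu_j$ and $\pa\bar z_j/\mu_j$ converges to $-h'$. By Hurwitz's theorem $h'$ divides $q$. This contradicts \eqref{eqn:zeros}.

\smallskip
{\sl 4. The case $c>0$.} The function $g=2i\ze\,\pa x$ is holomorphic in $D$. By \eqref{eqn:limit}, $g^2$ is rational and equals $y_r^2+c^2|w_r|^2\geq0$ on the circle. Its zeros and poles on the circle have even order, so $g$ extends meromorphically across the circle and is real there. Between the jumps, $g=x_\theta\geq0$ and $y_r\leq0$. Hence on the circle
$$
0\leq g+2\ze\,\pa y=\sqrt{y_r^2+c^2|w_r|^2}-|y_r|\leq c|w_r| .
$$
The upper bound allows only simple poles, and the lower bound excludes them. So $g+2\ze\,\pa y$ is holomorphic on $\bar D$, real on the circle and zero at the origin. It therefore vanishes identically. Then $w_r=0$ on the circle, which is impossible since $w$ has jumps.
\end{proof}

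\begin{coro}\label{cor:proper}
Suppose that $\beta$ is a braid, that $\beta_j\to\beta$ in $C^k$, and that the $u_j$ are normalized. Then a subsequence converges in $\cU$ to a point of $\cB_n$.
\end{coro}
\begin{proof}
By the normalization, any jump of $u$ has length less than $2\pi$. By Lemma \ref{lem:ghost} there are no jumps, so the convergence is uniform. The map $H(e^{inu})$ is conformal and has positive degree on the circle, so it is a Blaschke product. For sequences of the first kind, Lemma \ref{lem:compact} gives convergence in $C^2$. For the second kind this is automatic.
\end{proof}

\subsection{The Disc Count as an Euler Number}
Let $\beta$ be a tame braid. By Corollary \ref{cor:proper}, the zero set of $F_\beta$ is compact. Let $Z_m(\beta)$ be the algebraic number of zeros on the part of $\hat\cB_n$ where $\sum\sigma_l=m$, and put
$$
T(\beta)=(-1)^{n-1}\sum_mZ_m(\beta)\,a^{-m}.
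$$
For $n=1$ this is $1$. By the same corollary, the tame braids form an open set on which $T$ is locally constant.

\begin{theo}\label{thm:braid}
If $\beta$ is a tame braid with closure $K$, then $N_K(a)=a^{\wri(\beta)}T(\beta)$. In particular $N_{\rm unknot}(a)=1$.
\end{theo}
\begin{proof}
By Lemma \ref{lem:tame} we may assume that $\beta$ is generic. With $z=H(e^{inu})$ we have
$$
E_{\ga_0}(u)=n\pi+2\int_D|\bar\pa z|^2 ,
$$
so $\cB_n$ is the set of minima of $E_{\ga_0}$. A real function $v$ lies in the kernel of the Hessian exactly when $vf$ extends holomorphically to $D$. By reflection, such functions form a space of dimension $2n+1$. Modulo M\"obius fields this space is $T_u\cB_n$. Thus $\cB_n$ is a nondegenerate manifold of minima.

Next we expand in $\ep$:
$$
E_{\ga_\ep}(u)=E_{\ga_0}(u)+\ep^2\Bigl(E_\beta(u)-\frac12\int|\beta(u)|^2\re(\bar z\Lambda z)\,d\theta\Bigr)+O(\ep^4).
$$
On $\cB_n$ we have $\bar z\Lambda z=nu'$, so the integral is constant there. Lyapunov-Schmidt reduction along $\cB_n$ therefore gives the reduced function $\mathrm{const}+\ep^2E_\beta+O(\ep^4)$, with the error measured in $C^2$ on compact sets.

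Since $\beta$ is generic, each $\beta$-critical point lies under a unique zero of $F_\beta$. By \eqref{eqn:grad}, it is a nondegenerate critical point of $E_\beta|_{\cB_n}$. Near it, the components of the gradient are the complex conjugates of those of $F_\beta$, times nonvanishing functions. So the sign of its Hessian determinant is $(-1)^{n-1}$ times the sign of the zero.

Each $\beta$-critical point thus continues to a nondegenerate minimal disc
$$
X_\ep=\bigl(f+O(\ep^2),\ \ep w+O(\ep^3)\bigr)
$$
of $\ga_\ep$ with the same index. By Corollary \ref{cor:proper}, there are no other minimal discs when $\ep$ is small. Each $X_\ep$ is immersed, because $dw(c_l)\neq0$.

At $c_l$, the differential $dw$ is complex linear if $\sigma_l=1$ and antilinear if $\sigma_l=-1$. Lemma \ref{lem:unfold} gives $e(X_\ep,\nu)=\sum\sigma_l$ for $\nu=(0,1)$. Hence $\slk(X_\ep)=\wri(\beta)-\sum\sigma_l$, and the theorem follows from Proposition \ref{prop:N}.
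\end{proof}

\section{Gluing Formula}\label{sec:glue}

Consider a crossing change in a braid. Up to isotopy and rotation, it is realized by a smooth family $\beta_s$ with the following properties. For $s\neq0$, $\beta_s$ is a braid. The function $\beta_0$ fails to be a braid at exactly one pair $t_1,t_2$, where
$$
0<t_1<t_2<2\pi,\qquad t_2-t_1=2\pi n_2/n,\qquad e^{int_1}\neq1 .
$$
Finally, for small $s$ and $\tau$,
$$
\Delta(\tau,s):=\beta_s(t_1+\tau)-\beta_s(t_2+\tau)=\phi(\tau)+is,
$$
where $\phi(\tau)$ has the sign of $\tau$ and vanishes to infinite order at $0$.

Put $n_1=n-n_2$. After linear reparametrization, the restrictions of $\beta_0$ to $[t_2,t_1+2\pi]$ and $[t_1,t_2]$ are smooth braids $\beta^1$ and $\beta^2$, with $n_1$ and $n_2$ strands. Their closures are the components $K_1,K_2$ of the oriented smoothing. By Lemma \ref{lem:tame}, we may assume that $\beta_0$, $\beta^1$ and $\beta^2$ are tame.

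\begin{theo}[gluing formula]\label{thm:glue}
For small $s_0>0$ the braids $\beta_{\pm s_0}$ are tame. If $\beta_+$ is the one with the larger exponent sum and $\beta_-$ is the other, then
$$
T(\beta_+)-T(\beta_-)=(a^{-1}-a)\,T(\beta^1)\,T(\beta^2).
$$
\end{theo}

\subsection{Coordinates near a Node}
Replace the source and target discs by upper half-planes, so that $\infty$ corresponds to $u=0$ in the source and to $1$ in the target. Then $\cB_n$ becomes the space of functions
$$
f(\ze)=\ze+\sum_{l=1}^{n-1}\frac{m_l}{x_l-\ze},\qquad m_l>0,\quad x_1<\dots<x_{n-1},
$$
where $x_l$ is the point at which $u=2\pi l/n$. Let $I$ be the set of the $n_2$ indices with $t_1<2\pi l/n<t_2$. Define $\rho>0$ and $x$ by $\rho^2=\sum_Im_l$ and $\rho^2x=\sum_Im_lx_l$, and put
$$
f_1(\ze)=\ze+\sum_{l\notin I}\frac{m_l}{x_l-\ze},\qquad
f_2(\eta)=f_1(x)+\sum_{l\in I}\frac{m_l}{x_l-x-\rho^2\eta}.
$$
Define $\tau$ by requiring that the real number $f_1(x)$ correspond to $e^{in(t_1+\tau)}$, with $t_1+\tau$ between the same multiples of $2\pi/n$ as $t_1$.

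Given $f_1$, the number $\tau$ determines $x$. Given the class of $f_2$ in $\cB_{n_2}$, it determines the point $\eta=\infty$, and the expansion $f_2=f_1(x)-\eta^{-1}+O(\eta^{-3})$ then determines the coordinate $\eta$. So
$$
(f_1,f_2,\tau,\rho)\in\cB_{n_1}\times\cB_{n_2}\times\RR\times\RR_{>0}
$$
are coordinates on $\cB_n$. When $(f_1,f_2)$ ranges over a compact set, all small $\tau$ and all small $\rho>0$ occur.

As $\rho\to0$ we have three limits:
\begin{gather*}
f(\ze)\to f_1(\ze),\qquad f(x+\rho^2\eta)\to f_2(\eta),\\
\rho^{-1}\bigl(f(x+\rho\eta)-f_1(x)\bigr)\to f_1'(x)\eta-\eta^{-1}.
\end{gather*}
The third has one critical point $\eta_0=if_1'(x)^{-1/2}$ in the upper half-plane. If $f_1\in\cB^\circ_{n_1}$ and $f_2\in\cB^\circ_{n_2}$, the three limits account for all $n-1$ critical points of $f$, and these are simple.

The critical values extend smoothly to $\rho=0$. All but one tend to those of $f_1$ and $f_2$, and the last is $f_1(x)+2i\rho f_1'(x)^{1/2}+O(\rho^2)$. So for small $\rho$, the orientation of $\cB_n^\circ$ is the product orientation in the coordinates $(f_1,f_2,\tau,\rho)$.

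By dominated convergence, $w=H(\beta_s\circ u)$ also converges in each of the three charts. We trivialize the cotangent lines by these charts. Then $F_{\beta_s}$ extends to $\rho=0$, continuously in all variables including $s$. Write its three groups of components as $(F^1,F^2,F^0)$. At $\rho=\tau=s=0$ we have $F^1=F_{\beta^1}$ and $F^2=F_{\beta^2}$. In the third chart $w$ tends to $\beta_s(t_2+\tau)+\Delta(\tau,s)\arg(\eta)/\pi$. So at $\rho=0$,
\begin{equation}\label{eqn:neck}
2\pi i\eta_0\,F^0=\begin{cases}\overline{\Delta(\tau,s)},&\sigma_0=+1,\\ \Delta(\tau,s),&\sigma_0=-1,\end{cases}
\end{equation}
where $\sigma_0$ is the sign of the last critical point.

\begin{lemm}\label{lem:escape}
Let $s_j\to0$, and let $u_j$ be $\beta_{s_j}$-critical points with no convergent subsequence in $\cB_n$. Then along a subsequence $\rho\to0$ and $\tau\to0$, while $f_1$ and $f_2$ converge to a $\beta^1$-critical and a $\beta^2$-critical point.
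\end{lemm}
\begin{proof}
First normalize $u_j$ by prescribing the preimages of three points of the arc $(t_2,t_1+2\pi)$, with $u_j(\infty)=0$. By Lemma \ref{lem:ghost}, the only possible jump of the limit goes from $t_1$ to $t_2$. This jump must occur, since otherwise the sequence would converge. So away from the jump, the rational functions converge to a function of degree $n_1$. It follows that $f_1$ converges in $\cB_{n_1}$, that the poles $x_l$ with $l\in I$ tend to the jump, and that $\rho\to0$ and $\tau\to0$.

Now normalize by three points of $(t_1,t_2)$ instead. In the same way we obtain a limit of degree $n_2$. The point where $u_j=0$ tends to the new jump, so we may place both at $\infty$. The two normalizations then differ by affine maps. In the second one, the poles indexed by $I$ converge to distinct points and their residues to nonzero limits. Hence $f_2$ converges in $\cB_{n_2}$.

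In both normalizations, the divisibility of $q$ by $f'$ passes to the limit.
\end{proof}

\subsection{Proof of Theorem \ref{thm:glue}}
Choose compact domains $U_1\subset\cB^\circ_{n_1}$ and $U_2\subset\cB^\circ_{n_2}$ which contain the critical points of $\beta^1$ and $\beta^2$ in their interiors. Put $W=U_1\times U_2\times[-\tau_0,\tau_0]$. We make three choices in turn.

First choose $\tau_0$, and then $s_1$ and $\rho_1$, so small that the following holds for $|s|\leq s_1$ and $0\leq\rho\leq\rho_1$. The component $F^1$ has no zero with $f_1\in\pa U_1$, the component $F^2$ has none with $f_2\in\pa U_2$, and $F^0$ has none with $\tau=\pm\tau_0$. The last condition is possible by \eqref{eqn:neck}.

Next choose $s_0\leq s_1$ so that, for $|s|\leq s_0$, all $\beta_s$-critical points outside $W\times(0,\rho_1)$ lie in a fixed compact subset of $\cB_n^\circ$. This is possible by Lemma \ref{lem:escape} and the tameness of $\beta_0$. In particular $\beta_{\pm s_0}$ are tame.

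Finally, use \eqref{eqn:neck} to choose $\rho_0\leq\rho_1$ so that $F^0$ has no zero on $W\times[0,\rho_0]$ when $s=\pm s_0$.

As $s$ runs from $-s_0$ to $s_0$, the zeros outside $W\times(0,\rho_0)$ stay in a compact set, and they can enter or leave only through the face $\rho=\rho_0$. So the change in $Z_m$ is, up to a universal sign, the algebraic number of zeros of $(F^1,F^2,F^0)$ with $\sum\sigma_l=m$ over $W\times\{\rho_0\}\times[-s_0,s_0]$.

Deform $\rho_0$ to $0$, and then scale $(\tau,s)$ to zero in $F^1$ and $F^2$. No zero crosses the boundary, and the count becomes a product. The maps $\Delta$ and $\bar\Delta$ have degrees $1$ and $-1$. By \eqref{eqn:neck} we obtain
$$
T(\beta_+)-T(\beta_-)=\pm(a^{-1}-a)\,T(\beta^1)\,T(\beta^2).
$$
The sign is the same for all crossing changes. Indeed, $U_1$ and $U_2$ have even dimension, the orientation is the product orientation, and $\Delta$ alone determines which of $\beta_{\pm s_0}$ is $\beta_+$.

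To find the sign, take $n=2$ and $\wri(\beta_\pm)=\pm1$. Both closures are unknots, so Theorem \ref{thm:braid} gives $T(\beta_\pm)=a^{\mp1}$, while $T(\beta^1)=T(\beta^2)=1$. Hence the sign is $+$. \qed

\subsection{Proof of Theorem \ref{thm:main}}
We have
$$
\wri(\beta_\pm)=\wri(\beta^1)+\wri(\beta^2)+2\lk(K_1,K_2)\pm1 .
$$
By Theorems \ref{thm:braid} and \ref{thm:glue}, the invariant $N_K(a)$ satisfies \eqref{eqn:skein} for closed braids and equals $1$ on the unknot. So $N_K(a)=P_K(a)$ by Lemma \ref{lem:unique}. Proposition \ref{prop:generic} and Theorem \ref{thm:three} complete the proof. \qed

\section{Consequences and Examples}\label{sec:ex}

\subsection{Arbitrary Curves}
Part of the information in \eqref{eqn:main} survives without genericity.

\begin{coro}
Let $\ga$ be a smooth Jordan curve of type $K$ in $\RR^3$.
\begin{enumerate}
\item Either $\ga$ bounds a branched minimal disc, or for every monomial $a^m$ occurring in $P_K(a)$ it bounds an immersed minimal disc with $\slk=m$.
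\item If $\ga$ is real analytic and $P_K(a)\neq1$, then $\ga$ bounds at least two minimal discs.
\end{enumerate}
\end{coro}
\begin{proof}
Suppose that all minimal discs of $\ga$ are immersed. By Lemma \ref{lem:compact}, every disc of a nearby regular curve is immersed and has the self-linking number of a disc of $\ga$. So (1) follows from \eqref{eqn:main}.

If $\ga$ is real analytic, its least area disc is immersed \cite{Oss,Gul,GL}. If this is the only minimal disc, then $P_K(a)$ is a monomial by (1). But \eqref{eqn:skein} implies $P_K(1)=1$ and $P_K'(1)=0$, so $P_K(a)=1$.
\end{proof}

\subsection{Torus Knots}
For the positive $(p,q)$ torus knot with $p<q$, the formula of Jones \cite{Jon} gives (see \cite{Gor})
$$
P_K(a)=a^{(p-1)(q-1)}\sum_{l=0}^{p-1}(-1)^lS_l\,a^{2l},\qquad
S_l=\frac{(p+q-1-l)!}{pq\;l!\,(p-1-l)!\,(q-1-l)!}.
$$
There is no cancellation at $a=\sqrt{-1}$, so every regular curve of this type bounds at least $\sum_lS_l$ immersed minimal discs.

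In the notation of \cite[Section 2.3]{LLLZ}, the first coefficient is
$$
S_0=\frac{(p+q-1)!}{p!\,q!}=\sqrt{-1}\;p\;G_{0,((p),\emptyset,\emptyset)}(q/p).
$$
Thus this genus zero one-partition Hodge integral, at fractional framing, is a weighted count of minimal discs in $\RR^3$.

For $p=2$ the bound is $q$. These knots have representatives whose total curvature is arbitrarily close to $4\pi$. This gives a topological source for the phenomenon, found by B\"ohme \cite{Boh}, that such curves can bound arbitrarily many minimal discs.

\subsection{A Conjecture in All Genera}
For a minimal surface $X$ with boundary $L$, let $p(X)$ be the number of points at which $L$ crosses the interior of $X$.

\begin{conj}\label{conj:all}
Let $L$ be a generic oriented link in $\RR^3$. Then, as Laurent series in $\delta^{-1}$,
$$
\delta\,P_L\Bigl(a,\frac{a^{-1}-a}{\delta}\Bigr)=\sum_X(-1)^{\ind+b}\;\delta^{\chi}\,a^{\slk}\,(a+a^{-1})^{b}\,(1-\delta^{-2})^{(p-b)/2},
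$$
where $X$ runs over all compact oriented branched minimal surfaces with boundary $L$, and $\ind$, $b$, $\chi$, $\slk$, $p$ are evaluated at $X$.
\end{conj}

For a knot, the leading coefficient in $\delta$ is Theorem \ref{thm:main}.

We end with a heuristic check. Consider a symmetric positive trefoil close to a doubly covered circle. One expects it to bound five surfaces, all of index zero:
\begin{itemize}
\item three immersed discs with $\slk=2$ and $p=2$;
\item one disc with $b=1$, $\slk=3$ and $p=3$;
\item one embedded Seifert surface of genus one.
\end{itemize}
Their weights add up to
$$
\delta\bigl(3a^2-a^3(a+a^{-1})\bigr)(1-\delta^{-2})+\delta^{-1}=\delta\,(2a^2-a^4+a^2z^2),\qquad z=\frac{a^{-1}-a}{\delta},
$$
which is the predicted value. We have not proved that this list of surfaces is correct.

\end{document}
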